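# Calabi–Yau algebras and surgery presentations of Weinstein domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algebraic condition under which a Calabi–Yau algebra is the wrapped Fukaya category of a Weinstein domain. Let $A$ be a connective dg algebra of finite type over $\mathbb Q$ and let $n\ge 7$ be odd. We realize $A$ by a $2n$-dimensional Weinstein domain without stops, provided that its Calabi–Yau class is the Dennis trace of an element of $K_n(A)$ and a signature formula holds in $L$-theory. This is a symplectic analog of the Browder–Novikov existence theorem. If $H_0(A)$ is finite-dimensional and split, both conditions are automatic and we obtain a complete characterization. If $A$ is the coordinate ring of an affine variety, we obtain a criterion for the existence of a Weinstein mirror. The proof realizes algebraic surgeries on bimodules by branching the skeleton of a cotangent bundle.

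## 1. Introduction

### 1.1. From algebraic to geometric presentations

A handle presentation of a Weinstein domain $X^{2n}$ gives a presentation of its wrapped Fukaya category $\mathcal W(X)$. The index $n$ co-cores are generators [CDGG, GPS1]. Lazarev [La] showed that the index $n-1$ handles give relations, so that $H^n(X;\mathbb Z)$ surjects onto $K_0(\mathcal W(X))$ compatibly with the Dennis trace. He also realized certain changes of algebraic presentation by Weinstein homotopies. In this paper we start with the algebra alone and construct the domain.

One necessary condition is well known: $\mathcal W(X)$ is smooth and $n$-Calabi–Yau [Ga1]. It is not sufficient. For instance, a non-zero $\mathcal W(X)$ is never proper [Ga2], which excludes projective Calabi–Yau varieties. The known realization results concern particular families:

- chains on loop spaces of manifolds [Ab];
- Ginzburg algebras without potential, which come from plumbings [KaL, As];
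- mirrors built from toric or surface geometry [GS, HK].

See also [Sm] for quivers with potential coming from surfaces.

We work over $\mathbb Q$ with homological gradings, and all functors are derived. The category $\mathcal W(X)$ is pre-triangulated and $\mathbb Z$-graded, for some choice of grading and background class.

Let $A$ be a dg algebra with orthogonal idempotents $e_1,\dots,e_r$ summing to $1$, and put $R=H_0(A)$. Let $Tw\,A$ be the category of twisted complexes on the modules $e_iA$. Let $\mathcal T$ be the triangulated category of bimodules generated by the $Ae_i\otimes e_jA$. We call $A$ *finite* if $H_j(A)=0$ for $j<0$, the algebra $R$ is finitely presented, and the diagonal bimodule $A$ lies in $\mathcal T$. The path algebra of a finite non-negatively graded quiver, with any differential, is finite.

Exchanging the two factors is an anti-involution of $A^e=A\otimes A^{op}$. So $\mathcal T$ has a duality $D^*=\mathrm{Hom}_{A^e}(D,A^e)$. Let $L_n(\mathcal T)$ be the cobordism group of $n$-dimensional Poincaré objects, that is, objects with a symmetric isomorphism $D^*[n]\simeq D$ [Ra, Lu].

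A class $\eta\in HH_n(A)=\mathrm{Hom}(A^*[n],A)$ is *Calabi–Yau* if it is an isomorphism. It is automatically symmetric, because the involution on $HH_*(A)$ is part of the circle action. It therefore defines $[A,\eta]\in L_n(\mathcal T)$. There are two maps
$$\mathrm{tr}:K_n(A)\to HH_n(A),\qquad \sigma:K_n(A)\to L_n(\mathcal T).$$
The first is the Dennis trace. The second is induced by sending a projective module $E$ to the self-dual bimodule $E^\vee\otimes E$; see Section 2.1.

**Theorem 1.1.** *Let $A$ be finite and let $n\ge7$ be odd. Suppose there is $c\in K_n(A)$ such that*

1. *$\mathrm{tr}(c)$ is Calabi–Yau, and*
2. *$\sigma(c)=[A,\mathrm{tr}(c)]$ in $L_n(\mathcal T)$.*

*Then there is a Weinstein domain $X^{2n}$ with $\mathcal W(X)\simeq Tw\,A$.*

See Section 3.3 for the proof. In classical surgery theory [Wa], a Poincaré complex is homotopy equivalent to a closed manifold if it has a normal invariant with vanishing surgery obstruction. Here the Calabi–Yau algebra replaces the Poincaré complex, the class $c$ replaces the normal invariant, and (2) is the vanishing of the obstruction. We do not assume that the Calabi–Yau structure is exact or that $A$ is given by a potential.

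**Example 1.2.** Let $M^n$ be closed and stably framed, and let $A=C_*(\Omega M)$. The tautological local system pushes the fundamental class forward to an element of $K_n(A)$ satisfying (1) and (2); see Remark 2.2. In this case one solution is $T^*M$.

We expect (1) and (2) to be necessary when $X$ is stably parallelizable. We prove a converse only in the setting of Corollary 1.3, and we do not treat even $n$.

### 1.2. Algebras with no obstruction

A *strong* Calabi–Yau structure is a lift of a Calabi–Yau class to negative cyclic homology $HC^-_n(A)$. The next result is a noncommutative analog of the Sullivan–Barge theorem [Su] in odd dimensions.

**Corollary 1.3.** *Let $n\ge7$ be odd. Let $A$ be a connective dg algebra such that $H_0(A)$ is finite-dimensional and its semisimple quotient is a product of matrix algebras over $\mathbb Q$. Then $\mathrm{Perf}\,A\simeq\mathcal W(X)$ for some Weinstein domain $X^{2n}$ if and only if $A$ is smooth and has a strong $n$-Calabi–Yau structure.*

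*Proof.* Necessity is [Ga1]. For sufficiency, pass to a Morita equivalent algebra whose semisimple quotient is $\mathbb Q^r$, and lift the primitive idempotents. The modules $e_iA$ generate $K_0(A)$, and the bimodules $Ae_i\otimes e_jA$ generate $K_0(A^e)$. By Thomason's theorem [Th], $Tw\,A=\mathrm{Perf}\,A$ and $\mathcal T=\mathrm{Perf}\,A^e$. Hence $A$ is finite.

Since $HC_n^-(\mathbb Q^r)=0$, the Calabi–Yau structure lifts to the relative negative cyclic homology of $A\to\mathbb Q^r$. For a map that is surjective on $H_0$ with nilpotent kernel, the trace identifies this group with rational relative $K$-theory [Go2]. So a non-zero multiple of the Calabi–Yau class equals $\mathrm{tr}(c)$ for some $c$.

In characteristic zero, $L$-groups are unchanged by passing from a connective algebra to its $H_0$, and then to the quotient by a nilpotent ideal [Lu]. Thus $L_n(\mathcal T)=L_n(\mathbb Q^r\otimes\mathbb Q^r)=L_n(\mathbb Q)^r$, which vanishes for odd $n$. ∎

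A similar argument applies to many infinite-dimensional $H_0(A)$.

**Corollary 1.4.** *Let $A$ be finite with a strong $n$-Calabi–Yau structure, where $n\ge7$ is odd. Suppose that $R$ has a non-negative grading whose degree zero part is spanned by the $e_i$. If the Calabi–Yau structure maps to zero in $HC_n^-(R)$, then $Tw\,A\simeq\mathcal W(X)$ for some Weinstein domain $X^{2n}$.*

*Proof.* Apply [Go2] to $A\to R$ to obtain $c$. When $2$ is invertible, $L$-theory is invariant under polynomial extension [Kar]. So the $L$-groups of the graded ring $R^e$ are those of its degree zero part, and $L_n(\mathcal T)=0$. ∎

**Example 1.5.** Let $n\ge 7$ be odd, and let $\mu_m\subset SL_n$ act freely on $\mathbb A^n\setminus0$. Let $A$ be the derived quotient of the McKay algebra by the idempotent of the trivial character. It inherits a strong Calabi–Yau structure and satisfies the hypotheses of Corollary 1.3. By [KY], the singularity category of $\mathbb A^n/\mu_m$ is therefore the quotient of some $\mathcal W(X^{2n})$ by its proper objects, up to summands. See [BJK, LU] for earlier realizations of cluster categories in this form.

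### 1.3. Mirrors of affine varieties

Let $\mathcal Y$ be a smooth affine $n$-dimensional variety over $\mathbb Q$. Then $HH_n(\mathcal Y)=\Omega^n(\mathcal Y)$, the Calabi–Yau classes are the volume forms, and the Dennis trace is $d\log$. Taking $r=1$ in Theorem 1.1 gives the following.

**Corollary 1.6.** *Let $n\ge7$ be odd and suppose that $[\mathcal O_\Delta]=0$ in $K_0(\mathcal Y\times\mathcal Y)$. Suppose there is $c\in K_n(\mathcal Y)$ such that $d\log c$ vanishes nowhere and $\sigma(c)=[\mathcal O_\Delta,d\log c]$. Then there is a Weinstein domain $X^{2n}$ with $\mathrm{Perf}\,\mathcal W(X)\simeq D^b\mathrm{Coh}(\mathcal Y)$.*

This criterion uses no compactification, degeneration or torus fibration of $\mathcal Y$.

### 1.4. Branched skeleta

The domain is built in three steps. Throughout, we write $n=2k+1$, so $k\ge3$.

First, we represent $c$ by a closed manifold $M$ with a local system $E$ of free $A$-modules. This gives a functor from $A$-modules to local systems on $M$, whose failure to be fully faithful is measured by a self-dual bimodule $K$. We use surgery to concentrate $K$ in the middle dimensions. This is homology surgery in the sense of Cappell–Shaneson [CS]. It uses Vogel's method of acyclic extensions [Vo] and Goodwillie's computation of the homology of the Volodin space [Go1].

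Second, we kill $K$. A sphere in $M$ defines a whole matrix of classes in $K$, and ordinary surgery kills all the entries at once. We instead split the skeleton into three sheets near the sphere, which kills only the entries in a block triangle. This performs algebraic surgeries that no manifold realizes.

Third, we remove co-cores to make the functor essentially surjective. This follows the use of carved Lagrangian disks in [La] and by Lazarev–Sylvan [LS].

## 2. Algebraic presentations by manifolds

### 2.1. The signature map

Let $GL_N(A)$ be the monoid of self-equivalences of $A^N$. A *family* over a space is a local system $E$ of right $A$-modules with fiber $A^N$, or equivalently a map to $BGL_N(A)$. Put $E^\vee=\mathrm{Hom}_A(E,A)$ and $\mathfrak g=E^\vee\otimes E$, and let $\epsilon:\mathfrak g\to A$ be evaluation.

For projective modules $F,F'$ we have $(F'^\vee\otimes F)^*=F^\vee\otimes F'$. So $\mathfrak g$ is a local system of non-degenerate symmetric forms. If $M^n$ is closed and oriented, Poincaré duality makes
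$$D=D(M,E)=C_*(M;\mathfrak g)$$
an $n$-dimensional Poincaré object of $\mathcal T$.

The plus construction does not change framed bordism. So $c:S^n\to BGL(A)^+$ determines an element of $\Omega_n^{fr}(BGL(A))$. We say that a stably framed $(M,E)$ in this bordism class *represents* $c$, and we set $\sigma(c)=[D(M,E)]$.

This is well defined. A bordism gives a cobordism of Poincaré objects. Replacing $E$ by $E\oplus A$ adds a hyperbolic object and an object induced from $L_n(\mathbb Q)=0$.

**Proposition 2.1.** *Suppose $(M,E)$ represents $c$ and $\mathrm{tr}(c)$ is Calabi–Yau. Let $K$ be the fiber of $\epsilon:D\to A$. Then $D$ is the orthogonal sum of $(A,\mathrm{tr}(c))$ and $K$. In particular, $[K]=\sigma(c)-[A,\mathrm{tr}(c)]$.*

*Proof.* The form on $\mathfrak g$ is the element $\mathrm{id}\otimes\mathrm{id}$ of $\mathfrak g\otimes_{A^e}\mathfrak g=\mathrm{End}(E)\otimes\mathrm{End}(E)$. The map $\epsilon\otimes\epsilon$ sends it to the Hattori–Stallings trace of $\mathrm{id}_E$ in $A\otimes_{A^e}A$. Integrating this family of traces over $M$ gives the Dennis trace. So the composite
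$$A^*[n]\xrightarrow{\epsilon^*}D^*[n]\simeq D\xrightarrow{\epsilon}A$$
is $\mathrm{tr}(c)$. Since it is invertible, $A$ splits off orthogonally. ∎

**Remark 2.2.** The functor $\mathcal C\mapsto L(\mathcal C^{op}\otimes\mathcal C)$ preserves finite products, because the cross terms are hyperbolic. So $\sigma$, like $\mathrm{tr}$, comes from a map of spectra. Both can therefore be computed from any stably framed $(M,E)$ whose fundamental class pushes forward to $c$. In Example 1.2 this gives $K=0$. We do not use this remark in any proof.

### 2.2. The Volodin space

Let $G=\{\pm1\}^{rN}$ be the group acting by signs on the $rN$ summands $e_iA$ of $A^N$. Let $St_N$ denote the Steinberg group, with generators $x_{ab}(t)$.

**Proposition 2.3.** *Given $c\in K_n(A)$, there is a finitely presented ring $R_{\mathbb Z}$ containing the $e_i$, with $R_{\mathbb Z}\otimes\mathbb Q=R$, such that the following holds. For all large $N$ there is a connected space $Z$ with a family $E$ of rank $N$ satisfying:*

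1. *The group $\pi=\pi_1Z$ is $St_N(R_{\mathbb Z})\rtimes G$ and is finitely presented. The monodromy of $E$ is the standard one. Moreover $Z$ contains $BG$, over which $E$ is given by the sign action.*
2. *For $j\le k+2$, we have $\tilde H_j(Z;\mathbb Q)=0$ and $\epsilon:H_j(Z;\mathfrak g)\to H_j(A)$ is bijective.*
3. *Some stably framed manifold $M\to Z$ represents $c$.*

*Proof.* Model $A$ by a simplicial ring. Choose any $R_{\mathbb Z}$ as in the statement and put $\mathcal A=A\times_RR_{\mathbb Z}$. Since $K$-theory commutes with filtered colimits, $c$ comes from $K_n(\mathcal A)$ after we invert an integer in $R_{\mathbb Z}$.

For a partial order $\tau$ on a finite set $S$, let $T^\tau$ be the simplicial group of $\tau$-unitriangular $S\times S$ matrices over $\mathcal A$. The Volodin space is $B_S=\bigcup_\tau BT^\tau$. It carries a tautological family with fiber $A^S$. Write $B_N$ for $S=\{1,\dots,N\}$ and $B_\infty$ for the union. We use three known facts.

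- We have $\pi_1B_N=St_N(R_{\mathbb Z})$ [Sus]. For $N\ge4$, the Steinberg group of a finitely presented ring is finitely presented [KM].
- The space $B_\infty$ is the homotopy fiber of $BGL(\mathcal A)\to BGL(\mathcal A)^+$ [Sus, FOV]. In particular, it is acyclic.
- For a discrete ring and a rational bimodule $P$, the homology of $B_\infty$ with coefficients in the finite matrices over $P$ is the Hochschild homology with coefficients in $P$ [Go1].

Apply the last fact to the free bimodule in each simplicial degree. There the homology is concentrated in degree zero, where it is computed by $\epsilon$. Hence $\epsilon:C_*(B_\infty;\mathfrak g)\to A$ is a quasi-isomorphism.

We now pass to finite $N$ by the method of representation stability [CEF]. Let $C_S$ be the cone of either $C_*(B_S;\mathfrak g)\to A$ or $C_*(B_S;\mathbb Q)\to\mathbb Q$. It is functorial for injections of finite sets, and $\mathrm{colim}_NC_N$ is acyclic.

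We claim that the total cofiber of the cube $(C_{S'})_{S'\subset S}$ has no homology in degrees $j$ with $2j+2<|S|$. The spaces $B_{S'}$ are covered by the $BT^{\tau|S'}$, and these are closed under intersection. So it suffices to check the claim for a single order $\tau$ on $S$.

The rational chains of a nilpotent group with unipotent coefficients are naturally quasi-isomorphic to the Chevalley–Eilenberg chains of its Lie algebra [Go1, SW]. In that model, the total cofiber is spanned by the monomials that involve every index in $S$. A monomial of degree $j$ involves at most $2j+2$ indices, which proves the claim.

These total cofibers give the generators of a minimal projective resolution of the functor $C$. So we may assume that, in degree $j$, the complex $C$ is a sum of summands of the functors $\mathbb Q[\mathrm{Inj}([m],-)]$ with $m\le2j+2$.

Let $d=2n+4$, and let $\mathfrak S_{N-d}$ permute the last $N-d$ indices. For $m\le d$, the $\mathfrak S_{N-d}$-coinvariants of $\mathbb Q[\mathrm{Inj}([m],[N])]$ are independent of $N\ge2d$. So for $j\le n$ the coinvariants of $H_j(C_N)$ agree with their colimit, which is zero. But every irreducible constituent of $\mathbb Q[\mathrm{Inj}([m],[N])]$ has non-zero coinvariants. Hence $H_j(C_N)=0$ for $j\le n$ and $N\ge2d$.

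Finally, by the second fact, $c$ is given by a map $S^{n-1}\to B_\infty$ together with a null-homotopy in $BGL(\mathcal A)$. The space $B_\infty\cup e^n$ has plus construction $S^n$, which maps to $BGL(A)^+$ by $c$. So it receives a stably framed manifold representing $c$. By compactness, all of this happens at some finite $N$.

Set $Z=\bigcup_\tau B(T^\tau\rtimes G)\cup e^n$. Taking homotopy orbits under $G$ does not change the homology computed above, because $\epsilon$ is $G$-invariant. The $n$-cell does not affect degrees up to $n-2$, and $k+2\le n-2$. ∎

### 2.3. Two quotients of the group ring

**Proposition 2.4.** *Let $\Gamma$ be a finitely generated group. Let $\mathcal S$ be a finite set of absolutely irreducible finite-dimensional $\mathbb Q$-representations such that $\mathrm{Ext}^1_\Gamma$ vanishes on $\mathcal S\cup\{\mathbb Q\}$. Let $I\subset\mathbb Q\Gamma$ be the annihilator of $\mathcal S$.*

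1. *There is a finite column $x$ generating $I$ as a left ideal, and a square matrix $\rho\equiv1\pmod I$ with $\rho x=0$. The same holds with left and right exchanged.*
2. *Suppose $\mathbb Q\notin\mathcal S$, and let $Q$ be a connected space with a homomorphism $\Gamma\to\pi_1Q$. Then there are finite connected $2$-complexes $Y_0,Y_1\to Q$ with the following property. A local system of complexes $F$ on $Q$ satisfies $C^*(Y_0;F)=C^*(Y_1;F)=0$ if and only if $I$ annihilates $H_*(F)$.*

*Proof.* The ideal $I$ has finite codimension in a finitely generated algebra, so it is finitely generated on either side. The module $\mathbb Q\Gamma/I^2$ is finite-dimensional with composition factors in $\mathcal S$, hence semisimple. So $I=I^2$, and $x=\beta x$ for some matrix $\beta$ over $I$. Take $\rho=1-\beta$.

For (2), write $\mathcal R_0=\mathbb Q\Gamma/I$ and start with a wedge of $m$ circles generating $\Gamma$. With coefficients in $\mathcal R_0$, its $H_0$ vanishes, so its $H_1$ is free of rank $m-1$. Since $H_1(\Gamma;\mathcal R_0)=0$, every element of this module has a multiple represented by a relator of $\Gamma$. Attach $m-1$ discs along relators giving a basis, and call the result $Y_0$.

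To get $Y_1$, add one null-homotopic circle for each entry of $x$. Then attach discs along products of conjugates of these circles, so that the relative boundary matrix is a non-zero multiple of $\rho$.

Both complexes are $\mathcal R_0$-acyclic, which proves one implication. Conversely, if $C^*(Y_1,Y_0;F)=0$, then $\rho$ acts invertibly on columns of elements of $H_*(F)$. Since $\rho x=0$, the column $x$ acts by zero. ∎

We apply this to $\Gamma=St_N(\mathbb Z^r)\rtimes G$, which maps to $\pi$. Up to finite groups, $\Gamma$ is $SL_N(\mathbb Z)^r$. So $H^1(\Gamma;-)$ vanishes on algebraic representations [BMS].

Let $W_1,\dots,W_r$ be the standard representations. Let $\mathfrak s_{ij}=\mathrm{Hom}(W_j,W_i)$ for $i\ne j$, and let $\mathfrak s_{ii}=\mathfrak{sl}(W_i)$. Let $I_{st}$ be the annihilator of the $W_i$, and let $I_{ad}$ be the annihilator of $\mathbb Q$ and all the $\mathfrak s_{ij}$. Put
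$$\mathcal R=\mathbb Q\pi/(I_{ad}).$$
The involution $g\mapsto g^{-1}$ descends to $\mathcal R$.

A bar will denote $H_0$ of the fiber. Thus $\bar{\mathfrak g}$ is the space of $N\times N$ matrices over $R\otimes R$. It is an $\mathcal R$-module by conjugation, and it has a commuting $R$-bimodule structure. Let $\mathfrak s=\ker(\epsilon:\bar{\mathfrak g}\to R)$.

A *flag* is a decomposition $A^N=E_1\oplus E_2\oplus E_3$ given by dividing the $rN$ summands $e_iA$ into three possibly empty sets. It determines
$$\mathfrak n=\bigoplus_{a<b}E_b^\vee\otimes E_a,\qquad \mathfrak n^*=\bigoplus_{a>b}E_b^\vee\otimes E_a .$$
Both $\bar{\mathfrak n}$ and $\bar{\mathfrak n}^*$ lie in $\mathfrak s$.

**Proposition 2.5.**

1. *The monodromy induces an isomorphism $\mathbb Q\pi/(I_{st})\cong M_N(R)$.*
2. *There is an idempotent $e\in\mathcal R$ with $\mathcal R/(e)=\mathbb Q$ and $\mathcal Re\cong\mathfrak s$.*
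3. *For any flag, every bimodule map $\bar{\mathfrak n}\to\mathfrak s$ is given by the action of an element of $\mathbb Q\pi$.*

*Proof.* By the density theorem, in both quotients the image of $G$ lies in the span of $St_N(\mathbb Z^r)$. So both quotients are generated by the $x_{ab}(t)$.

(1) The quotient contains $M_N(\mathbb Q)$ unitally, so it has the form $M_N(B)$. The element $x_{12}(t)$ commutes with $x_{ab}(1)$ whenever $a\ne2$ and $b\ne1$. It is therefore of the form $u+ve_{12}$ with $u,v\in B$.

The commutator relations with the $x_{ab}(1)$ force $u=1$ and make $v$ independent of the indices. The remaining Steinberg relations say that $t\mapsto v$ is a ring homomorphism. We obtain a surjection $M_N(R)\to M_N(B)$, and the monodromy is a left inverse to it.

(2) Let $e\in\prod\mathrm{End}(\mathfrak s_{ij})$ be the projection onto the $(1,2)$ matrix entries. Consider the diagonal copy of $SL_N(\mathbb Z)$. Every $\mathcal R$-module is a sum of trivial and adjoint representations of it, and $e$ projects onto the weight $\alpha=\varepsilon_1-\varepsilon_2$. Under conjugation, $\mathcal R$ is an algebraic representation of $SL_N$ whose weights are sums of at most two roots.

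The commutation relations used in (1) show that $x_{12}(t)$ is a sum of extremal vectors of weights $0$, $\alpha$ and $2\alpha$. The same holds for the other pairs of indices. Taking weight zero parts in $x_{13}(t)=[x_{12}(t),x_{23}(1)]$ shows that the weight zero part is always $1$.

So the $x_{ab}(t)$ are unipotent, and their logarithms $\ell_{ab}(t)$ satisfy the relations of the Steinberg Lie algebra $\mathfrak{st}_N(R)$. Now compare weights in $\ell_{13}(t)=[\ell_{12}(t),\ell_{23}(1)]$. Since $\mathrm{ad}\,\ell_{23}(1)$ is injective on the weight $2\alpha$, the element $\ell_{12}(t)$ has pure weight $\alpha$. It follows that the $\ell_{ab}(t)$ act by zero on any module killed by $e$. Thus $\mathcal R/(e)=\mathbb Q$.

The module $\mathcal Re$ is generated by the root vector $e$. So the Lie algebra $\mathfrak{st}_N(R)\ltimes\mathcal Re$ is graded by the root system $A_{N-1}$. By Berman–Moody [BM], for $N\ge4$ such a Lie algebra is a quotient of $\mathfrak{st}_N(B)$, where $B$ is a root space with an associative product defined by the bracket. Here $B$ is a split square-zero extension of $R$ by a bimodule, and that bimodule is generated by $e$.

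Hence $\mathcal Re$ is a quotient of the part of $\mathfrak{st}_N(R\oplus R^e)$ that is linear in $R^e$. The kernel of $\mathfrak{st}_N\to\mathfrak{sl}_N$ is $HC_1$ [KL], and its linear part is $HH_1(R;R^e)=0$. So we have a surjection $\mathfrak s\to\mathcal Re$ sending the generator $e_{12}(1\otimes1)$ to $e$. Acting on that generator gives the inverse map.

(3) The bimodule $\bar{\mathfrak n}$ is a direct sum of cyclic projective bimodules. They are generated by linearly independent matrix units in the various $\mathfrak s_{ij}$. Given one such unit, some element of $\mathrm{End}(\mathfrak s_{ij})\subset\mathcal R$ kills the others and sends it to the $(1,2)$ unit. By (2), that unit can then be sent to any element of $\mathfrak s$ fixed by the same idempotent of $R^e$. ∎

### 2.4. Surgery below the middle dimension

All surgeries in this section are on spheres of dimension at most $k$, along elements of the relative homotopy groups of $M\to Z$. Such spheres embed by general position, and they can be framed so that the stable framing extends over the trace. So the manifold continues to represent $c$.

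An element $s\in\pi_{k+1}(Z,M)$ gives a $k$-sphere in $M$ together with a trivialization of $E$ over it. It therefore defines a map $\mathfrak g[k]\to K$.

**Proposition 2.6.** *There is a stably framed $M\to Z$ representing $c$ such that:*

1. *$\pi_1M=\pi$, and the $3$-skeleton of $BG\subset Z$ lifts to $M$ up to homotopy;*
2. *$H_j(K)=0$ for $j<k$;*
3. *for every flag, every map $\mathfrak n[k]\to K$ has a positive multiple that is the restriction of the map defined by some $s\in\pi_{k+1}(Z,M)$.*

*Proof.* Start with the manifold of Proposition 2.3. Take its connected sum with the boundary of a regular neighborhood of a finite $3$-skeleton of $BG$ in $\mathbb R^{n+1}$. This provides the lift in (1). The lift survives all later surgeries because $3+k<n$. Since $\pi$ is finitely presented, we can also arrange $\pi_1M=\pi$.

Suppose that $H_i(Z,M;\mathcal R)=0$ for $i<j$, where $2\le j\le k+1$. Put $J=H_j(Z,M;\mathcal R)$. Then $H_j(Z,M;T)=J\otimes_{\mathcal R}T$ for every $\mathcal R$-module $T$, where the tensor product is underived.

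*Step 1: $J$ is finitely generated.* The quotient $J/Je\mathcal R=H_j(Z,M;\mathbb Q)$ is finite-dimensional. So it suffices to show that $Je=H_j(Z,M;\mathfrak s)$ is a finitely generated $R$-bimodule. There is an exact sequence
$$H_{j+1}(Z,M;\mathbb Q)\otimes R\to Je\to H_j(Z,M;\bar{\mathfrak g})\to H_j(Z,M;\mathbb Q)\otimes R\to0 .$$
The third term is the lowest homology group of $C_*(Z,M;\mathfrak g)$. By Proposition 2.3(2), it is the lowest homology group of the perfect bimodule $K[1]$, so it is finitely generated. The outer terms are finite sums of copies of the finitely presented bimodule $R$. The claim follows.

*Step 2: after surgeries that preserve $\mathcal R$-homology, $\pi_j(Z,M)\otimes\mathbb Q\to J$ is onto.* Let $i$ be least with $\Pi=\pi_i(Z,M)\otimes\mathbb Q\neq 0$, and suppose $i<j$. By the rational Hurewicz theorem, $\Pi\otimes_{\mathbb Q\pi}\mathcal R=0$.

Take a row $x=(x_l)$ generating $I_{ad}$ and a matrix $\rho$ with $x\rho=0$, as in Proposition 2.4(1). Then $\Pi$ is generated by the elements $yx_l$ with $y\in\Pi$. For each $y$, clear denominators and attach $i$-cells to $M$ along the $yx_l$. The relation $x\rho=0$ and the homotopy sequence of a triple then let us attach $(i+1)$-cells over $Z$ whose relative boundary matrix is a multiple of $\rho$. These finitely many cells together form an $\mathcal R$-acyclic extension.

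Do this for all $y$, and successively for all $i<j$. We obtain a complex $\hat M$ with the same $\mathcal R$-homology as $M$, such that $(Z,\hat M)$ is rationally $(j-1)$-connected. Now $\pi_j(Z,\hat M)\otimes\mathbb Q\to J$ is onto. By Step 1 and compactness, finitely many of the acyclic extensions already achieve this.

Realize their cells, which have dimension at most $j$, as the handles of a cobordism $\mathcal M$ from $M$ to $M'$. By duality, $H_*(\mathcal M,M';\mathcal R)=0$. The dual handles have index at least $n+1-j\ge j$. So $\pi_j(Z,M')\to\pi_j(Z,\mathcal M)$ is onto, and $M'$ is the required manifold.

*Step 3: conclusion.* If $j\le k$, surgery on finitely many generators kills $J$. By induction we reach $j=k+1$, which gives (2).

Next, $H_k(M;\mathbb Q)=H_{k+1}(Z,M;\mathbb Q)$ is a quotient of $J$. If it is non-zero, Step 2 gives an element of $\pi_{k+1}(Z,M)$ whose sphere is rationally non-zero in $M$. The meridian of such a sphere is rationally null in its complement, so surgery on it lowers the $k$-th Betti number by one. It also preserves the vanishing of $H_i(Z,M;\mathcal R)$ for $i\le k$. Repeat until $H_k(M;\mathbb Q)=0$, and apply Step 2 once more.

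Now $J\otimes_{\mathcal R}\mathfrak s\to J\otimes_{\mathcal R}\bar{\mathfrak g}=H_k(K)$ is onto. Since $\bar{\mathfrak n}$ is projective, any map $\bar{\mathfrak n}\to H_k(K)$ has the form $v\mapsto\sum y_l\otimes f_l(v)$, with $y_l\in J$ and bimodule maps $f_l:\bar{\mathfrak n}\to\mathfrak s$. By Proposition 2.5(3), it equals $v\mapsto y\otimes v$ for a single $y\in J$. A multiple of $y$ comes from $\pi_{k+1}(Z,M)$, which proves (3). ∎

### 2.5. Algebraic surgery in the middle dimension

Let $P$ be a finitely generated projective bimodule. A *surgery datum* on $D$ is a map $\phi:P[k]\to D$ together with a null-homotopy $\ell$ of the restricted symmetric form. Its *effect* is the fiber of the induced map $\mathrm{cone}(\phi)\to P^*[k+1]$ [Ra, Lu].

For fixed $\phi$, the choices of $\ell$ form a torsor over the $(-1)^{k+1}$-hermitian forms on $H_0(P)$. For $m\ne0$, the data $(\phi,\ell)$ and $(m\phi,m^2\ell)$ have the same effect.

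**Proposition 2.7.** *Assume the hypotheses of Theorem 1.1, and let $M$ be as in Proposition 2.6. Then there are finitely many flags, indexed by $\nu$, and a surgery datum $\bigoplus_\nu\mathfrak n_\nu[k]\to K\subset D$ whose effect on $D$ is isomorphic to $A$. We may assume that each $e_iA$ is a term of one of the flags.*

*Proof.* By Proposition 2.1, $K$ bounds an $(n+1)$-dimensional Poincaré pair $K\to C$ in $\mathcal T$. Since $2k<n+1$, algebraic surgery on the interior makes $H_j(C)=0$ for $j\le k$. Then both $C/K$ and its dual $C\simeq(C/K)^*[n+1]$ vanish in degrees at most $k$. So $C/K=P[k+1]$ with $P\in\mathcal T$ projective. The pair is then a surgery datum $P[k]\to K$ with zero effect.

For any projective $Q$, we may add $Q\oplus Q^*$ to $P$, with $\phi=0$ and $\ell$ hyperbolic on the new summand. This does not change the effect.

Projective bimodules modulo such summands form a group. Finite sums of bimodules $\mathfrak n$ form a subgroup, because $\mathfrak n^*$ is the bimodule of the reversed flag. This subgroup contains every $Ae_j\otimes e_iA$, since
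$$\mathfrak n(e_iA,\,e_jA,\,E')=\mathfrak n(e_iA\oplus e_jA,\,0,\,E')\oplus(Ae_j\otimes e_iA).$$
It therefore contains $P$, so $P\oplus Q\oplus Q^*\cong\bigoplus\mathfrak n_\nu\oplus Q'\oplus Q'^*$ for some $Q$ and $Q'$.

Enlarge $Q$ and $Q'$ until $Q'$ is a sum of copies of the free bimodule $\mathfrak n(A,0,A^{N-1})$. This gives the first claim. For the second, add the flags $(e_iA,0,E')$ together with their reverses. ∎

## 3. Geometric presentations by branched skeleta

### 3.1. Branching and carving

Let $M^n$ be closed and stably parallelizable. Let $V\subset M$ be a compact codimension zero submanifold with boundary $\Sigma$, and put $M_0=\overline{M\setminus V}$. Consider the space obtained by gluing three copies of $V$ to $M_0$ along $\Sigma$. We call $M_0$ and the three copies of $V$ its *sheets*.

Let $\mathcal C(M,V)$ be the category whose objects consist of the following data:

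- a local system of complexes $F$ on $M_0$;
- a diagram $0=F_0\to F_1\to F_2\to F_3=F|_\Sigma$ of local systems on $\Sigma$;
- for $a=1,2,3$, an extension $G_a$ of $\mathrm{cone}(F_{a-1}\to F_a)$ to a local system on the $a$-th copy of $V$.

**Proposition 3.1.** *Fix finitely many maps from finite connected $2$-complexes $Y_j$ to the sheets. Let $\mathcal C\subset\mathcal C(M,V)$ be the full subcategory of objects with zero cohomology on every $Y_j$. Then there is a Weinstein domain $X^{2n}$ such that $\mathrm{Perf}\,\mathcal W(X)^{op}$ is the category of compact objects of $\mathcal C$. Moreover, $\mathcal W(X)$ is generated by the objects corepresenting the stalks on the sheets.*

*Proof.* We use the following results of Ganatra–Pardon–Shende.

- For a Legendrian $\Lambda\subset S^*Q$, the category $\mathrm{Perf}\,\mathcal W(T^*Q,\Lambda)^{op}$ is the category of compact objects in $Sh_\Lambda(Q)$. Cotangent fibers corepresent stalks and linking disks corepresent microstalks. The functor from $\mathcal W(T^*\Lambda)$ is left adjoint to microlocalization [GPS2, Theorems 1.1 and 1.4].
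- Gluing Weinstein pairs along a common Weinstein hypersurface gives a homotopy pushout of wrapped categories [GPS1].
- Removing a critical handle gives the quotient by its co-core [GPS1].

First take the Legendrian in $S^*M$ conormal to two parallel co-oriented copies of $\Sigma$. A sheaf with this microsupport consists of local systems $G_1$ on $V$ and $F$ on $M_0$, with maps $G_1|_\Sigma\to F_2\to F|_\Sigma$. Its microlocalizations are the cones of these two maps. Glue a copy of $T^*V$ along each of the two copies of $\Sigma$. The resulting Weinstein domain has module category $\mathcal C(M,V)$.

Since $n\ge5$, we may embed the $Y_j$ disjointly in the interiors of the sheets. Let $O$ be a regular neighborhood of one of them. It is parallelizable, so it immerses in $\mathbb R^n$. By general position, it embeds after shrinking toward $Y_j$, and the complement is connected.

Regard $O$ as a subset of the open northern hemisphere of $S^n$, and let $\Lambda\subset S^*S^n$ be the microsupport of $\mathbb Q_O$. Replace the piece $T^*O$ of our domain by the pair $(T^*S^n,\Lambda)$, glued along $\Lambda\cong\partial O$.

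Now move $\Lambda$ by the geodesic flow for time $\pi/2$. By [GKS], this induces an equivalence of sheaf categories. Under it, the stalk at each pole becomes the cohomology of the closed hemisphere around that pole.

The moved Legendrian misses the cotangent fibers at the poles. Choose a Morse function on $S^n$ whose maxima are the two poles. These two fibers are then co-cores of critical handles, and no other handle is attached over them. Remove these two handles.

This restricts us to the sheaves in $Sh_\Lambda(S^n)$ with no cohomology on either hemisphere. The southern condition says that the sheaf vanishes on the connected set $S^n\setminus O$, so it is a local system on $O$. Its microlocalization is its restriction to $\partial O$. The northern condition says that its cohomology on $O\simeq Y_j$ is zero. Doing this for every $j$ gives $X$.

Along each gluing Legendrian, the two identifications with local systems may differ by a shift and a local system of signs. This is exactly the freedom in gluing the gradings and orientation data, and we choose those data to cancel the difference.

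Finally, each piece is generated by its cotangent fibers and linking disks. In $X$, these become zero or iterated cones of the objects corepresenting stalks on the sheets. ∎

### 3.2. Branching as algebraic surgery

Let $M$ be as in Proposition 2.6. Fix finitely many flags and elements $s_\nu\in\pi_{k+1}(Z,M)$, and represent the $s_\nu$ by disjoint framed spheres $S_\nu^k\subset M$.

The trace of surgery on this link is a cobordism over $Z$. It gives a surgery datum $\bigoplus_\nu\mathfrak g[k]\to D$ [Ra]. The null-homotopy in this datum pushes each sphere off the whole link using its framing. We call its restriction to $P=\bigoplus_\nu\mathfrak n_\nu$ the *datum of the link*.

Let $Q_8$ be the quaternion group, and let $\chi_1,\chi_2,\chi_3$ be its non-trivial characters. Each flag defines a homomorphism $Q_8\to G$ that acts by $\chi_a$ on $E_a$. By Proposition 2.6(1), the map $S^3/Q_8\to BG$ lifts to $M$.

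Since $k\ge3$, general position gives disjoint embeddings of the complexes $(S^3/Q_8)\vee S^k_\nu$. Let $V_\nu$ be their regular neighborhoods, and put $V=\bigsqcup V_\nu$. Then $\pi_1M_0=\pi$ and $\pi_1\partial V_\nu=\pi_1V_\nu=Q_8$. The disc $s_\nu$ gives a splitting
$$E|_{V_\nu}=(E_1\otimes\chi_1)\oplus(E_2\otimes\chi_2)\oplus(E_3\otimes\chi_3).$$
So $U\mapsto E\otimes_AU$, filtered by the partial sums of this splitting, defines a functor
$$\Phi:\mathrm{Mod}\,A\to\mathcal C(M,V)$$
on left modules.

**Proposition 3.2.** *If the effect of the datum of the link is isomorphic to $A$, then $\Phi$ is fully faithful.*

*Proof.* For finitely generated projective right modules $F$ and $F'$,
$$\mathrm{Hom}_{\mathbb Q}(F\otimes_AU,F'\otimes_AU')=\mathrm{Hom}_A\big((F'^\vee\otimes F)\otimes_AU,U'\big).$$
We say that the bimodule $F'^\vee\otimes F$ corepresents the left side. In this sense, $D$ corepresents morphisms of local systems on $M$, and $\mathfrak n$ corepresents the components that raise the filtration. So the morphisms on $M$ that preserve the filtration over all of $V$ are corepresented by
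$$D_1=\mathrm{cone}\big(C_*(V;\mathfrak n)\to D\big).$$

Such a morphism restricts to a morphism in $\mathcal C(M,V)$. The fiber of this restriction consists of the strictly filtration-lowering morphisms over $V$ that are trivialized on $\Sigma$. Hence $\mathrm{Hom}(\Phi U,\Phi U')$ is corepresented by
$$D'=\mathrm{fib}\big(D_1\to C_*(V,\Sigma;\mathfrak n^*)\big).$$

Over $V_\nu$, the local systems $\mathfrak n$ and $\mathfrak n^*$ are sums of constant systems twisted by the non-trivial characters $\chi_a\chi_b$. These characters have no homology on $S^3/Q_8$. So $C_*(V;\mathfrak n)=P[k]$, generated by the spheres. Dually, $C_*(V,\Sigma;\mathfrak n^*)=P^*[k+1]$, and the map from $D$ is intersection with the spheres.

We compare the two null-homotopies of $P[k]\to D\to P^*[k+1]$. Between different components, both come from disjointness. On a single component, the one defining $D'$ comes from the vanishing of the coefficient map $\mathfrak n\to\mathfrak g\to\mathfrak n^*$. The push-off homotopy is a chain with coefficients in $\mathfrak n$, so it also projects to zero. Therefore $D'$ is the effect of the datum of the link, and $D'\simeq A$.

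The action of $\Phi$ on morphisms is induced by a bimodule map $D'\to D_1\to A$, where $D_1\to A$ extends $\epsilon$. The maps $D\to D_1\leftarrow D'$ and $\epsilon$ are bijective on $H_0$. An endomorphism of the bimodule $A$ that is bijective on $H_0$ acts on homology by a unit, so it is invertible. ∎

**Proposition 3.3.** *Let $(\phi,\ell)$ be any surgery datum with $\phi:\bigoplus_\nu\mathfrak n_\nu[k]\to K\subset D$. Then $(m\phi,m^2\ell)$ is the datum of a link for some $m>0$.*

*Proof.* By Proposition 2.6(3), there is a link with datum $(m\phi,\ell')$ for some $m>0$ and some $\ell'$. The difference $\delta=m^2\ell-\ell'$ is a $(-1)^{k+1}$-hermitian form on $\bigoplus\bar{\mathfrak n}_\nu$.

We can push $S^k_\mu$ through $S^k_\nu$ along an arc representing any $g\in\pi$, with either sign, and with $\mu=\nu$ allowed. This is a homotopy of the link, so it preserves $m\phi$. As in the usual formula for linking numbers [Wa], it changes $\ell'$ by $\lambda+(-1)^{k+1}\lambda^*$. Here $\lambda$ has the single non-zero block
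$$\bar{\mathfrak n}_\mu\subset\bar{\mathfrak g}\xrightarrow{\ \pm g\ }\bar{\mathfrak g}\to\bar{\mathfrak n}_\nu^* .$$
By Proposition 2.5(3), these blocks span $\mathrm{Hom}(\bar{\mathfrak n}_\mu,\bar{\mathfrak n}_\nu^*)$ over $\mathbb Q$. Since $\delta=\frac12(\delta+(-1)^{k+1}\delta^*)$, there is an integer $q>0$ such that $q^2\delta$ is a sum of such changes.

Replace each sphere by the band sum of $q$ parallel copies of it. Taking parallel copies pulls the datum back along the sum map, and band sums are changes of basis. So the new link has datum $(qm\phi,q^2\ell')$. Crossing changes now add $q^2\delta$, which gives $(qm\phi,q^2m^2\ell)$. ∎

### 3.3. Realizing the category

*Proof of Theorem 1.1.* Take $M$ from Proposition 2.6 and the surgery datum from Proposition 2.7. Realize a rescaling of the datum by a link, using Proposition 3.3. By Proposition 3.2, the functor $\Phi:\mathrm{Mod}\,A\to\mathcal C(M,V)$ is fully faithful.

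Apply Proposition 2.4(2) on the sheet $M_0$, to the group $\Gamma$ and the ideal $I_{st}$. Apply it also on the $a$-th copy of each $V_\nu$, to the group $Q_8$ and the character $\chi_a$. Let $\mathcal C\subset\mathcal C(M,V)$ be the subcategory cut out by the resulting $2$-complexes. By Proposition 2.5(1), an object lies in $\mathcal C$ exactly when both of the following hold:

- $\pi$ acts on $H_*(F)$ through $M_N(R)$;
- on each $V_\nu$, the group $Q_8$ acts on $H_*(G_a)$ by $\chi_a$.

The functor $\Phi$ takes values in $\mathcal C$. We show that its image is all of $\mathcal C$.

For an object of $\mathcal C$, the connecting maps $H_j(G_a)\to H_{j-1}(F_{a-1})$ are $Q_8$-equivariant. They vanish because the characters $\chi_a$ are distinct. So the filtration is injective on homology, and truncating all of the local systems gives another object of $\mathcal C$.

Consider an object concentrated in degree zero. Its local system $F$ is an $M_N(R)$-module, so it equals $R^N\otimes_RU$ for some $R$-module $U$. The filtration and the $G_a$ are then determined by the decomposition of $F|_\Sigma$ into characters of $Q_8$. So the object is $\Phi U$.

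Limits and colimits in $\mathcal C$ are computed on stalks, and $\Phi$ preserves them. Since $\Phi$ is fully faithful, its image is closed under extensions, limits and colimits. Every object is obtained from its homology objects by these operations. Hence $\mathcal C\simeq\mathrm{Mod}\,A$.

Proposition 3.1 now gives a Weinstein domain $X^{2n}$ such that $\mathrm{Perf}\,\mathcal W(X)^{op}$ is the category of perfect left $A$-modules. Dualizing identifies $\mathrm{Perf}\,\mathcal W(X)$ with the category of perfect right $A$-modules. Under this identification, $\mathcal W(X)$ is generated by $A^N$ and the terms $E_a$ of the flags. These are sums of the modules $e_iA$, and each $e_iA$ occurs among them. Therefore $\mathcal W(X)\simeq Tw\,A$. ∎
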